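# Maximal Sidon sets of cube-root size

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\{1,\dots,N\}$ contains an inclusion-maximal Sidon set of size $O(N^{1/3})$. This is best possible up to the constant and answers a question of Erdős, Sárközy and Sós. We also prove that the smallest maximal Sidon set in $\mathbb F_2^n$ has size $\Theta(2^{n/3})$. The binary construction gives linear codes of covering radius 3 whose covering density tends to $9/8$.

## 1. Introduction

A set of integers is *Sidon* if its sums $a+b$ with $a\le b$ are distinct. A subset of $\mathbb F_2^n$ is *Sidon* if no four distinct elements sum to zero. Let $\operatorname{sat}(N)$ and $\operatorname{sat}(\mathbb F_2^n)$ be the least sizes of inclusion-maximal Sidon subsets of $\{1,\dots,N\}$ and of $\mathbb F_2^n$.

Our starting point is the view of maximality as a covering property, used by Czerwinski and Pott [2, §§2, 4] and building on [1, 10]. A Sidon set $M\subseteq\mathbb F_2^n$ is maximal exactly when $M+M+M=\mathbb F_2^n$. Such sets correspond to linear codes of minimum distance at least 5 and covering radius at most 3. Czerwinski and Pott use the correspondence with codes to bound the largest Sidon sets. We use the covering viewpoint to find the smallest maximal ones.

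Covering gives the lower bounds at once. In the binary case $2^n\le |M|+\binom{|M|}3$. If $S$ is maximal in $\{1,\dots,N\}$, then every integer in that interval equals $a+b-c$ or $(a+b)/2$ for some $a,b,c\in S$, so $N\le |S|^3+|S|^2$.

### Previous results

Erdős, Sárközy and Sós [4] asked whether $\operatorname{sat}(N)=O(N^{1/3})$. This is Problem 156 in Bloom's list of Erdős problems. The best known upper bounds were
$$\operatorname{sat}(N)=O\big((N\log N)^{1/3}\big),\qquad \operatorname{sat}(\mathbb F_2^n)=O\big((n2^n)^{1/3}\big),$$
due to Ruzsa [11] and to Redman, Rose and Walker [10] respectively. The recent general theorem of Schillewaert and Verstraëte on small maximal independent sets also carries a logarithmic factor; see [12, §9.2] for a discussion of Sidon sets.

The *covering density* of a binary linear code of length $\ell$, redundancy $n$ and covering radius 3 is $2^{-n}\sum_{i\le3}\binom{\ell}{i}$. Its least asymptotic value is the constant $f(3)\ge1$ of Green's Problem 40 [7]. The best known bound was $f(3)\le1.35935$, due to Davydov, Marcugini, Pambianco and Wu [3]. For nonlinear covering codes of low density, see Etzion and Greenberg [6].

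### New results

**Theorem 1.** $\operatorname{sat}(N)=\Theta(N^{1/3})$.

**Theorem 2.** For every odd $k\ge3$ there is an explicit maximal Sidon set of size $3\cdot2^k$ in $\mathbb F_2^{3k+2}$. Consequently there is a binary linear code of length $3\cdot2^k-1$, redundancy $3k+2$, minimum distance at least 5 and covering radius 3. In particular, $f(3)\le 9/8$.

**Theorem 3.** $\operatorname{sat}(\mathbb F_2^n)=\Theta(2^{n/3})$, with no restriction on $n$.

The sets in Theorem 2 are asymptotically within a factor $(9/8)^{1/3}<1.041$ of the counting bound. We do not optimise the constants in Theorems 1 and 3. The proofs of Theorems 1 and 2 are elementary. Theorem 3 uses the Chebotarev density theorem over finite fields.

## 2. The integers: proof of Theorem 1

As in Ruzsa's argument [11], we construct a Sidon set that blocks all points outside an exceptional set, and the exceptional set has room for only $O(N^{1/3})$ further points.

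Our set is $A\cup C$, where $A$ is a short, dense Sidon set and $C$ is spread along the interval. Each target $n$ has a constant number $K$ of candidate representations $a-a'+c$, each correct up to two carries. The main point is that only polynomially many (in $K$) sequences of carries occur, whatever the size of $N$. So one fixed sequence of $K$ corrections, built into $C$, repairs at least one candidate for every target.

### 2.1. Two Sidon sets

We work in $\{0,\dots,N-1\}$, with $N$ sufficiently large. Put
$$P(K)=2(3K^3+1)^3(36K^5+1)^{63}.$$
Fix a positive integer $K$ such that
$$P(K)\,(8/9)^K<1,\tag{1}$$
and let $L=6K$. By Bertrand's postulate, choose odd primes $r,p$ with
$$N^{1/3}<r\le2N^{1/3},\qquad 12Lr<p\le24Lr.$$
Thus $p=O(N^{1/3})$, and we may assume $2p^2\le N$.

Write $[z]_m$ for the least nonnegative residue of $z$ modulo $m$. Following Erdős and Turán [5], we use the fact that, modulo an odd prime, $x+y$ and $x^2+y^2$ determine the multiset $\{x,y\}$.

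Define
$$a_x=x+2p[x^2]_p\quad(0\le x<p),\qquad A=\{a_x:0\le x<p\}\subset[0,2p^2).$$
Since $x+y<2p$, the sum $a_x+a_y$ determines $x+y$ and $[x^2]_p+[y^2]_p$. Hence $A$ is Sidon. Its elements are distinct modulo $p$, and $a_0=0$.

The second set must remain Sidon under arbitrary corrections. For $u\ge0$ put
$$w_u=3\big([u]_L+2L[u^2]_r\big).$$
Then $2w_u+2<12Lr<p$. Let $\Omega=\{0,1,2\}\times\{-1,0,1\}$. Given *corrections* $(\xi_u,\eta_u)\in\Omega$, put
$$c_u=p\xi_u+2pw_u+2p^2\big(\lfloor u/K\rfloor+\eta_u\big).\tag{2}$$

**Lemma 4.** For every choice of corrections, and for $0\le u,v<r$, the sum $c_u+c_v$ determines the multiset $\{u,v\}$.

*Proof.* Let $h=\lfloor u/K\rfloor+\lfloor v/K\rfloor+\eta_u+\eta_v$. Then
$$\frac{c_u+c_v}{p}=(\xi_u+\xi_v)+6([u]_L+[v]_L)+12L([u^2]_r+[v^2]_r)+2ph.$$
The first three terms are nonnegative and total less than $2p$. Also $\xi_u+\xi_v<6$ and $[u]_L+[v]_L<2L$. So the sum determines $h$, $[u]_L+[v]_L$ and $[u^2]_r+[v^2]_r$.

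Now $K(h-2)\le u+v<K(h+4)$. This range consists of $L$ consecutive integers and we know $u+v$ modulo $L$, so we know $u+v$. We also know $u^2+v^2$ modulo $r$. These determine $\{u,v\}$. ∎

### 2.2. Carry words

Let $n\ge0$ with $p\nmid n$. Write uniquely
$$n=d+pe+2pb+2p^2j,\qquad 0<d<p,\quad e\in\{0,1\},\quad 0\le b<p,\quad j\ge0.$$
For $0\le t<K$, define $x_t,y_t\in\{0,\dots,p-1\}$ by
$$x_t-y_t\equiv d,\qquad x_t+y_t\equiv d^{-1}(b-w_{Kj+t})\pmod p.\tag{3}$$
Then $x_t^2-y_t^2\equiv b-w_{Kj+t}\pmod p$. Hence
$$\kappa_t=\frac{d-x_t+y_t}{p},\qquad \lambda_t=\frac{b-w_{Kj+t}-[x_t^2]_p+[y_t^2]_p}{p}\tag{4}$$
are integers. Each of the seven quantities in the numerators lies in $[0,p)$, so $\kappa_t\in\{0,1\}$ and $\lambda_t\in\{-1,0,1\}$.

Define the *carry word* of $n$ to be
$$\sigma(n)=\big((e+\kappa_t,\lambda_t)\big)_{0\le t<K}\in\Omega^K.$$
It does not depend on the corrections. For $u=Kj+t$, equations (2) and (4) give
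$$a_{x_t}-a_{y_t}+c_u=n+p(\xi_u-e-\kappa_t)+2p^2(\eta_u-\lambda_t).\tag{5}$$
Thus the left side equals $n$ whenever $(\xi_u,\eta_u)=\sigma(n)_t$.

We count carry words using a standard bound for hyperplane arrangements.

**Lemma 5.** Fix $v_0,\dots,v_{K-1}\in\{0,\dots,H\}^D$. As $\theta$ ranges over $[0,1)^D$, the sequence $(\lfloor v_t\cdot\theta\rfloor)_{0\le t<K}$ takes at most $(DHK+1)^D$ values.

*Proof.* The sequence is determined by which of the inequalities $v_t\cdot\theta\ge s$ hold, for $0\le t<K$ and $1\le s\le DH$. Choose one $\theta$ for each pattern that occurs. For small $\varepsilon>0$, the chosen points lie in distinct open regions cut out by the hyperplanes $v_t\cdot\theta=s-\varepsilon$. An arrangement of at most $m$ hyperplanes in $\mathbb R^D$ has at most $\sum_{i\le D}\binom mi\le(m+1)^D$ regions. Take $m=DHK$. ∎

**Lemma 6.** There are at most $P(K)$ distinct carry words.

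*Proof.* Given $n$, put $\alpha=[K^2j^2]_r$, $\beta=[2Kj]_r$ and
$$m_t=\left\lfloor\frac{\alpha+\beta t+t^2}{r}\right\rfloor\qquad(0\le t<K).$$
Then $0\le m_t\le t+t^2<K^2$. By Lemma 5 with the vectors $(1,t,t^2)$, there are at most $(3K^3+1)^3$ possible sequences $(m_t)$. Fix one such sequence and one of the two values of $e$. Consider only those $n$ having these data.

Since $K$ divides $L$, we have $[Kj+t]_L=[Kj]_L+t$. Therefore
$$w_{Kj+t}=3\big([Kj]_L+t+2L(\alpha+\beta t+t^2-rm_t)\big).$$
This is an integer linear combination of $1,t,t^2,m_t$, with coefficients depending on $n$ but not on $t$. By (3), the same holds modulo $p$ for $x_t$ and $y_t$. Put
$$v_t=(1,\ t,\ t^2,\ t^3,\ t^4,\ m_t,\ tm_t,\ t^2m_t,\ m_t^2)\in\{0,\dots,K^4\}^9.$$
These vectors are the same for all $n$ under consideration. Each of the seven sequences
$$d,\quad b,\quad w_{Kj+t},\quad x_t,\quad y_t,\quad [x_t^2]_p,\quad [y_t^2]_p\qquad(0\le t<K)$$
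has the form $z_t=[v_t\cdot Z]_p$ for some $Z\in\{0,\dots,p-1\}^9$.

For each of them, record which quarter of $[0,p)$ contains $z_t$. This is the number
$$\lfloor4z_t/p\rfloor=\big[\,\lfloor 4v_t\cdot Z/p\rfloor\,\big]_4.$$
By Lemma 5, applied to the vectors $4v_t$ with $\theta=Z/p$, each sequence has at most $(36K^5+1)^9$ possible records. The seven together have at most $(36K^5+1)^{63}$.

If two integers have the same seven records, then corresponding quantities in the numerators of (4) differ by less than $p/4$. Their values of $\kappa_t$ therefore differ by less than 1, and so do their values of $\lambda_t$. These values are integers, so the two carry words are equal. Multiplying the counts gives $P(K)$. ∎

**Lemma 7.** There is a word $\omega\in\Omega^K$ that agrees with every carry word in at least one position.

*Proof.* A uniformly random word differs from a given word in every position with probability $(8/9)^K$. Apply the union bound, Lemma 6 and (1). ∎

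### 2.3. The maximal set

Take $\omega$ from Lemma 7 and let $J=\lfloor N/(2p^2)\rfloor$. Define
$$C=\{c_{Kj+t}:3\le j\le J-2,\ 0\le t<K\},\qquad\text{with }(\xi_{Kj+t},\eta_{Kj+t})=\omega_t.$$
All indices used are less than $KJ\le KN/(2p^2)<r$. By (2),
$$2p^2(j-1)\le c_{Kj+t}<2p^2(j+2),$$
so $C\subset[4p^2,N)$. All elements of $C$ are multiples of $p$. Giving the unused index $0$ the correction $(0,0)$ makes $c_0=0$, so Lemma 4 shows that $C\cup\{0\}$ is Sidon.

*The set $A\cup C$ is Sidon.* Suppose $s_1+s_2=s_3+s_4$ with all $s_i\in A\cup C$. If both terms on one side lie in $A$, the sum is less than $4p^2$. Then all four terms lie in $A$, and the relation is trivial. Otherwise we may assume $s_2,s_4\in C$, so that $s_1\equiv s_3\pmod p$. If this residue is nonzero, then $s_1,s_3\in A$ and hence $s_1=s_3$. If it is zero, all four terms lie in $C\cup\{0\}$. In both cases the relation is trivial.

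*Every Sidon extension is small.* Let $S\subseteq\{0,\dots,N-1\}$ be a maximal Sidon set containing $A\cup C$. Suppose that $p\nmid n$ and that $j=\lfloor n/(2p^2)\rfloor$ satisfies $3\le j\le J-2$. Then $n\notin A\cup C$. By Lemma 7 and (5), for some $t$ we have
$$n+a_{y_t}=a_{x_t}+c_{Kj+t}.$$
Hence $n\notin S$. It follows that
$$S\subseteq[0,6p^2)\ \cup\ [N-4p^2,N)\ \cup\ \big(p\mathbb Z\cap[0,N)\big).$$
Since $N<p^3$, each of these three sets of integers is an arithmetic progression with at most $6p^2$ terms. A Sidon subset of such a progression has distinct positive differences, so its size $s$ satisfies $\binom s2<6p^2$. This gives $s\le4p$. Therefore $|S|\le12p=O(N^{1/3})$, which proves Theorem 1. ∎

## 3. An explicit binary construction: proof of Theorem 2

Let $q=2^k$ with $k\ge3$ odd, and let $F=\mathbb F_q$. Cubing permutes $F$. The absolute trace satisfies $\operatorname{Tr}(1)=1$, so the values of $s^2+s+1$ on $F$ are exactly the elements of trace 1.

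Write the nonzero elements of $\mathbb F_2^2\subset F^2$ as $10,01,11$. Define
$$\gamma_\tau(x)=(x\tau,\ x^3,\ \tau)\in G_0:=F^2\times F\times\mathbb F_2^2,$$
$$M=\{\gamma_\tau(x):x\in F,\ \tau\in\{10,01,11\}\}.$$
Then $|M|=3q$ and $G_0\cong\mathbb F_2^{3k+2}$.

**$M$ is Sidon.** The classical BCH set $\{(x,x^3):x\in F\}$ is Sidon. Indeed, if $x+x'=d\ne0$, then $x^3+x'^3=d^3+dxx'$, so the sum of two distinct points determines $\{x,x'\}$.

Suppose four distinct points of $M$ sum to zero. The last coordinate forces the three values of $\tau$ to occur with multiplicities of equal parity. The multiplicities add up to four, so all are even. Four points with the same $\tau$ contradict the BCH property. Two pairs give $(x+x')\tau=(y+y')\tau'$ with $\tau\ne\tau'$, which forces $x=x'$. This is again a contradiction.

**$M+M+M=G_0$.** Take a target $(a_1,a_2,b,\tau)$. The group $GL_2(\mathbb F_2)$, acting simultaneously on $F^2$ and $\mathbb F_2^2$, preserves $M$. So we may assume that $\tau=00$ or $\tau=11$.

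*Case 1: $\tau=00$.* We have
$$\gamma_{10}(a_1+t)+\gamma_{01}(a_2+t)+\gamma_{11}(t)=\big(a_1,\ a_2,\ (t+a_1+a_2)^3+a_1a_2(a_1+a_2),\ 00\big).$$
The third coordinate takes every value as $t$ varies.

*Case 2: $\tau=11$ and $d=a_1+a_2\ne0$.* We have
$$\gamma_{10}(ds)+\gamma_{10}(ds+d)+\gamma_{11}(a_2)=\big(a_1,\ a_2,\ a_2^3+d^3(s^2+s+1),\ 11\big),$$
$$\gamma_{01}(ds)+\gamma_{01}(ds+d)+\gamma_{11}(a_1)=\big(a_1,\ a_2,\ a_1^3+d^3(s^2+s+1),\ 11\big).$$
So the target is covered if $(b+a_2^3)/d^3$ or $(b+a_1^3)/d^3$ has trace 1. The sum of these two elements is $s_0^2+s_0+1$ with $s_0=a_1/d$, and this has trace 1. Hence exactly one of them has trace 1.

*Case 3: $\tau=11$ and $a_1=a_2=a$.* Fix $\theta\in F\setminus\mathbb F_2$. Then
$$\gamma_{11}(a+t)+\gamma_{11}(a+\theta t)+\gamma_{11}(a+t+\theta t)=\big(a,\ a,\ a^3+(\theta^2+\theta)t^3,\ 11\big).$$
Again the third coordinate takes every value.

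Thus $M$ is a maximal Sidon set.

**The code.** Translate $M$ to contain $0$; this preserves both properties just proved. As in [2], use its $3q-1$ nonzero elements as the columns of a parity-check matrix. No nonempty set of at most four columns sums to zero, so the minimum distance is at least 5. Every vector is a sum of at most three columns, so the redundancy is $3k+2$ and the covering radius is at most 3. The radius equals 3 because $1+\binom{3q}2<4q^3$. The covering density is
$$\frac{\binom{3q}3+3q}{4q^3}\longrightarrow\frac98 .$$
This proves Theorem 2. ∎

For $k=3$ the density is exactly 1, so the code is the binary Golay code. The three-block form of $M$ parallels Turyn's construction of that code.

## 4. All binary dimensions: proof of Theorem 3

For large $n$, write $n=3k+2+s$ with $k$ odd and $0\le s\le5$. Let $W=\mathbb F_2^s$ and $G=G_0\times W\cong\mathbb F_2^n$. We put one copy of $M$ in each coset of $G_0$, choosing the copies so that their union is Sidon after a bounded number of deletions.

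Let $I=\{10,01,11\}\times W$. Call the three indices with a given $w$ a *layer*. Call a subset of $I$ *admissible* if it contains no whole layer. Given $2\times2$ matrices $(g_w)_{w\in W}$, put $v_{(\tau,w)}=g_w\tau$.

**Proposition 8.** For all sufficiently large $k$, there are matrices $g_w$ over $F=\mathbb F_{2^k}$ such that:

1. the vectors $v_\alpha$, $\alpha\in I$, are pairwise linearly independent;
2. for every admissible 4-set $Q$, the system $\sum_{\alpha\in Q}x_\alpha v_\alpha=0$, $\sum_{\alpha\in Q}x_\alpha^3=0$ has only the zero solution over $F$.

### 4.1. Deduction of Theorem 3

Put
$$T=\{(xg_w\tau,\ x^3,\ \tau,\ w):x\in F,\ (\tau,w)\in I\}.$$
Each $g_w$ is invertible and $w+w+w=w$, so Section 3 gives $T+T+T=G$. Let $Z$ consist of the points of $T$ with $x=0$, and let $B=T\setminus Z$. Then $|Z|\le96$ and $|T|\le96q$.

We claim that $B$ is Sidon. If four distinct points of $B$ sum to zero, so do their indices $(\tau,w)$. Hence the indices are all equal, form two pairs, or are all distinct. The first case contradicts the BCH property, and the second contradicts part 1 of the proposition. In the third case the indices form an admissible set, because a whole layer and one further index have nonzero $\tau$-sum. This contradicts part 2.

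Extend $B$ to a maximal Sidon set $S$. No point of $S\setminus B$ lies in $B+B+B$. Each translate of $B$ contains at most one point of $S\setminus B$, since two such points would have the same sum as two distinct points of $B$. Finally,
$$G=(B+B+B)\cup(Z+T+B)\cup(Z+Z+Z).$$
Therefore $|S|\le|B|+|Z||T|+|Z|^3=O(q)=O(2^{n/3})$. ∎

### 4.2. Proof of Proposition 8

We use the following case of the Chebotarev density theorem for varieties over finite fields [8, 9].

> Let $\Phi_1,\dots,\Phi_m$ be separable cubics over $\mathbb F_2(z_1,\dots,z_\nu)$ whose product has Galois group $S_3^m$ over $\overline{\mathbb F}_2(z_1,\dots,z_\nu)$. As $q=2^k\to\infty$, the proportion of points of $\mathbb F_q^\nu$ at which all the $\Phi_i$ specialise to irreducible cubics over $\mathbb F_q$ tends to $3^{-m}$.

If $W=0$, there are no admissible 4-sets and we take $g_0$ to be the identity. Otherwise, regard the entries of the $g_w$ as indeterminates. Let $R$ be the polynomial ring they generate over $\overline{\mathbb F}_2$, and let $\mathbb K$ be its fraction field. For an admissible set $P$ of size 3 or 4, put
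$$\Delta_P=\sum_{\{\alpha,\beta\}\subseteq P}\det(v_\alpha,v_\beta)^3,$$
where the sum is over two-element subsets.

**Step 1: one cubic for each 4-set.** Let $Q$ be an admissible 4-set, with vectors $u_1,\dots,u_4$ in a fixed order. By admissibility, their eight coordinates are linearly independent linear forms, so they can be taken among the variables of $R$. Put $p_{ij}=\det(u_i,u_j)$ and write
$$u_3=au_1+bu_2,\qquad u_4=cu_1+du_2.$$
In the ring $R[1/p_{12}]$, we may use $a,b,c,d$ as variables in place of the coordinates of $u_3,u_4$.

The linear equation in part 2 says $x_1=ax_3+cx_4$ and $x_2=bx_3+dx_4$. The cubic equation then becomes $\sum_{i=0}^3\phi_ix_3^{3-i}x_4^i=0$, where
$$\phi_0=1+a^3+b^3,\quad \phi_1=a^2c+b^2d,\quad \phi_2=ac^2+bd^2,\quad \phi_3=1+c^3+d^3.$$
So part 2 holds for $Q$ whenever $p_{12}$ specialises to a nonzero value and
$$\Phi_Q(X)=\phi_0X^3+\phi_1X^2+\phi_2X+\phi_3$$
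specialises to an irreducible cubic.

In characteristic 2, the discriminant of $\Phi_Q$ is $\delta^2$, where
$$\delta=\phi_0\phi_3+\phi_1\phi_2=1+a^3+b^3+c^3+d^3+(ad+bc)^3=\Delta_Q/p_{12}^3.$$
Also $\phi_0=\Delta_P/p_{12}^3$, where $P$ consists of the first three indices of $Q$.

The cubic $\Phi_Q$ is irreducible over $\mathbb K$. Indeed, setting $a=b=d=0$ preserves its degree and gives $X^3+1+c^3$. This has no root, because the squarefree polynomial $1+c^3$ is not a cube of a rational function.

**Step 2: $\Delta_Q$ is irreducible in $R$.** Write $u_i=(X_i,Y_i)$. Then $\Delta_Q=g(X_4,Y_4)+h$, where
$$g(X,Y)=\sum_{i=1}^3(Y_iX+X_iY)^3,\qquad h=p_{12}^3+p_{13}^3+p_{23}^3.$$
Setting $u_1=(1,0)$, $u_2=(0,1)$, $u_3=0$ gives $g=X^3+Y^3$ and $h=1$. So the generic $g$ has nonzero discriminant, and $h\ne0$.

The projective cubic $g(X,Y)+hU^3=0$ is therefore smooth, and hence irreducible. Thus $\Delta_Q$ is irreducible as a polynomial in $X_4,Y_4$ over the field generated by the other variables. Two of its coefficients are $\sum_{i\le3}Y_i^3$ and $\sum_{i\le3}X_i^3$, which are coprime. Gauss's lemma finishes the step.

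**Step 3: if $P\ne Q$ is admissible of size 3 or 4, then $\Delta_Q\nmid\Delta_P$.** Both are forms of degree 6 over $\mathbb F_2$. So it suffices to show that $\Delta_P\notin\{0,\Delta_Q\}$.

Write $v_\alpha=(X_\alpha,Y_\alpha)$ and choose a layer $\Lambda$ meeting $P$. Set $Y_\alpha=0$ for $\alpha\in\Lambda$ and $X_\beta=0$ for $\beta\notin\Lambda$. Then $\Delta_P$ becomes
$$\sum_{\alpha\in P\cap\Lambda}\ \sum_{\beta\in P\setminus\Lambda}X_\alpha^3Y_\beta^3,$$
and similarly for $\Delta_Q$. The forms $X^3,Y^3,(X+Y)^3$ are linearly independent, and different layers use disjoint variables. Hence all the products $X_\alpha^3Y_\beta^3$ with $\alpha\in\Lambda$, $\beta\notin\Lambda$ are linearly independent. Both $P\cap\Lambda$ and $P\setminus\Lambda$ are nonempty, so the displayed sum is nonzero and determines $P$.

**Step 4: the Galois group is a full product.** Let $E$ be the splitting field of $\prod_Q\Phi_Q$ over $\mathbb K$. Fix $Q$. Consider the discrete valuation of $\mathbb K$ given by $\Delta_Q$, with residue field $\mathfrak k$. Extend it to $E$, and let $\mathcal I$ be the inertia group.

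The determinants $\det(v_\alpha,v_\beta)$ with $\alpha\ne\beta$ are nonzero of degree 2, so they are units for this valuation. By Steps 1 and 3, every $\Phi_{Q'}$ has integral coefficients and unit leading coefficient. If $Q'\ne Q$, its discriminant is also a unit. Its roots then have distinct reductions, so $\mathcal I$ fixes them.

For $Q$ itself,
$$\phi_0\Phi_Q(X)\equiv(\phi_0X+\phi_1)(\phi_0X^2+\phi_2)\pmod\delta .$$
We show that $\phi_0\phi_2$ is not a square in $\mathfrak k$. The derivation
$$\mathcal D=\frac{\partial\delta}{\partial c}\frac{\partial}{\partial a}+\frac{\partial\delta}{\partial a}\frac{\partial}{\partial c}$$
of $R[1/p_{12}]$ kills $\delta$. It therefore induces a derivation of $\mathfrak k$, which kills all squares. At $(a,b,c,d)=(0,0,1,0)$ we have $\delta=0$ but $\mathcal D(\phi_0\phi_2)=1$. So $\mathcal D(\phi_0\phi_2)\ne0$ in $\mathfrak k$, as required.

The residue field of $E$ thus contains $\sqrt{\phi_2/\phi_0}$, which is inseparable over $\mathfrak k$. The order of $\mathcal I$ is the ramification index times the inseparable residue degree [13, Ch. I, §7], so it is even. An involution in $\mathcal I$ transposes two roots of $\Phi_Q$ and fixes the roots of all the other cubics. Since $\Phi_Q$ is irreducible, the conjugates of this involution generate the whole factor $S_3$ belonging to $Q$. This holds for every $Q$, so
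$$\operatorname{Gal}(E/\mathbb K)=\prod_Q S_3.$$

**Step 5: specialisation.** By Chebotarev's theorem, the proportion of choices of $(g_w)$ over $F$ that make every $\Phi_Q$ an irreducible cubic tends to a positive constant. Part 1 fails for a proportion $O(1/q)$. Only six spaces $W$ occur, so for all large $k$ some choice satisfies both parts. This proves Proposition 8 and completes the proof of Theorem 3. ∎
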